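# The Schwarz P surface has least area in the cubic torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed, embedded, orientable, nonflat minimal surface in $\mathbb R^3/\mathbb Z^3$. We prove that the area of $M$ is at least that of the Schwarz P surface, $2.3451\ldots$, with equality only for the translates of this surface. Nothing is assumed about the genus or the symmetries of $M$. The proof rests on two sharp inequalities for the projection of a periodic minimal surface along one of its periods.

## 1. Introduction

In the 1860s, Schwarz [21] found the triply periodic minimal surface now called the P surface. It projects to an embedded surface $P$ of genus three in the cubic torus $\mathbb T=\mathbb R^3/\mathbb Z^3$. This torus contains many other embedded minimal surfaces. Meeks [9] produced infinitely many of genus three in every flat $3$-torus, and Traizet [23] obtained every genus $g\ge3$.

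The classical periodic examples are usually characterized by their genus. Meeks, Pérez and Ros [10] did this for the Riemann examples, Lazard-Holly and Meeks [7] for the doubly periodic Scherk surfaces, and Pérez and Traizet [18] for the saddle towers. Pérez, Rodríguez and Traizet [17] classified the doubly periodic tori with parallel ends. These proofs deform the surface through its flux, and they depend on the genus being small.

A second kind of theorem replaces the genus by the area. Meeks and Wolf [11], assuming an infinite symmetry group, and Bi [1], in general, characterized the catenoid and the singly periodic Scherk surfaces by their area growth. In the round $3$-sphere, Marques and Neves [8] proved that the Clifford torus has least area among the closed embedded minimal surfaces that are not totally geodesic. We prove the corresponding statement in $\mathbb T$. We know of no earlier sharp result of this type for triply periodic surfaces.

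**Theorem 1.** *If $M\subset\mathbb T$ is a closed, connected, embedded, orientable minimal surface which is not flat, then*
$$\operatorname{Area}(M)\ \ge\ \operatorname{Area}(P)=2.3451\ldots$$
*Equality holds only if $M$ is a translate of $P$.*

**Remark 1.** Orientability is necessary: the Schwarz D surface has a one-sided quotient in $\mathbb T$ of area about $1.919$. The theorem concerns the cubic lattice only, and it does not address the classification problem in $\mathbb R^2\times\mathbb S^1$ raised in [17].

As in [17], the basic invariant is the flux. We project $M$ along a period and call the components of the complement of the image its *holes*. The argument has three steps.

- *Two inequalities.* The flux across the direction of projection bounds the area of the holes from below. The flux along it bounds their perimeter from above. Both bounds hold in any genus and are equalities for $P$.
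- *Surfaces of small area.* The holes of $P$ are very nearly round, so the isoperimetric inequality loses almost nothing. A surface with area at most that of $P$ must therefore have two large holes per period, both almost round.
- *Uniqueness around $P$.* The holes satisfy exact moment identities. These force them to lie near the positions they have in $P$, and prevent them from being rounder than the holes of $P$.

Several ideas come from elsewhere. The convex potential of Section 3 is the classical one for minimal graphs, summed over the sheets, and we apply Lewy's transformation to it (see [13]). It plays the role of the Ronkin function of a plane curve. Our first inequality is modeled on the bound for the area of an amoeba due to Passare and Rullgård [16] and Mikhalkin and Rullgård [12]; see also Serre [22]. The second is an infinitesimal Steiner symmetrization, in the spirit of Brock [2]. The moment identities are of the type introduced by Richardson [19]. The transformed holes of $P$ solve the same free boundary problem as Vigdergauz's periodic inclusions [24, 5], and our treatment of nearly round sets follows Fuglede [4].

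The paper is organized as follows. Section 2 fixes notation, and Section 3 proves the two inequalities. Section 4 describes $P$. The second step is carried out in Section 5 and the third in Sections 6 and 7. Section 8 contains the proof of Theorem 1. All numerical bounds are evaluations of explicit expressions and can be checked with a pocket calculator.

## 2. Preliminaries.

### 2.1. Projections.

Let $M$ be as in Theorem 1, with Gauss map $N$ and lift $\widetilde M\subset\mathbb R^3$. By the strong halfspace theorem [6], two disjoint properly immersed minimal surfaces in $\mathbb R^3$ are planes. So $\widetilde M$ is connected and separates $\mathbb R^3$ into two regions. Since $M$ is orientable, $\mathbb Z^3$ preserves both, and they project to the two sides $\Omega^\pm$ of $M$. Put
$$t_i=\int_M(1-N_i^2)\,dA,\qquad\text{so that}\qquad t_1+t_2+t_3=2\operatorname{Area}(M).$$
The number $t_i$ is the flux of the coordinate $x_i$ through any of its level sets.

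Let $\Pi(x_1,x_2,x_3)=(x_1,x_2)$. The set $\{N_3=0\}$ is a finite union of analytic arcs. Each of them is either vertical or consists, up to finitely many points, of ordinary folds of $\Pi|_M$. Hence the critical values of $\Pi|_M$ form a finite union of points and analytic arcs of finite length.

Near a noncritical value, $M$ consists of an even number $n$ of graphs $u_1,\dots,u_n$. We write
$$W_i=\sqrt{1+|\nabla u_i|^2},\qquad \xi_i=\nabla u_i/W_i,$$
so that $\operatorname{div}\xi_i=0$. Two graphs meet at each fold. If $\mathbf n$ is the unit normal of the projected fold pointing to the side they cover, then $\xi_i\to-\mathbf n$ on the lower graph and $\xi_i\to\mathbf n$ on the upper one.

A *hole* is a component of $\mathbb R^2-\Pi(\widetilde M)$. It is *positive* or *negative* according to whether the vertical circles over it lie in $\Omega^+$ or $\Omega^-$. We count holes modulo $\mathbb Z^2$, and denote by $\mathfrak a^\pm$ the total area of the holes of each sign. The same definitions apply to the other two coordinate directions.

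### 2.2. Nearly round convex sets.

The isoperimetric deficit of a convex set $K$ of perimeter $q$ is $\delta(K)=q^2/4\pi-|K|$. It does not change when $K$ is replaced by an outer parallel body. If $q=2\pi$ and the Steiner point of $K$ is the origin, then the support function of $K$ is $1+v$, with $v=\operatorname{Re}\sum_{n\ge2}c_ne^{in\theta}$. We write $K=K(v)$, and we have
$$\delta(K)=\|v\|^2:=\frac12\int_0^{2\pi}(v'^2-v^2)\,d\theta=\frac\pi2\sum_{n\ge2}(n^2-1)|c_n|^2 .$$
It follows that
$$\sup v^2\le\frac3{2\pi}\|v\|^2,\qquad \int v^2\le\frac23\|v\|^2,\qquad \int v'^2\le\frac83\|v\|^2. \tag{1}$$

We call $v$ *admissible* if $1+v$ is such a support function and $\|v\|\le0.033$. Then $\partial K(v)$ lies in the annulus $\mathcal A=\{0.977\le|z|\le1.023\}$. Let $B=\{|z|<0.976\}$, and define
$$I_f(v)=\int_{K(v)-B}f\,dA,\qquad C_f=0.81\sup_{\mathcal A}|\nabla f|+\frac{10}3\sup_{\mathcal A}|f|.$$
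Here $f$ may be complex valued, and $|\nabla f|$ is the largest modulus of a directional derivative.

**Lemma 1.** *Let $v,\tilde v$ be admissible and $w=v-\tilde v$.*

1. $|I_f(v)-I_f(\tilde v)|\le2.16\,\|w\|\sup_{\mathcal A}|f|$.
2. *If $K(\tilde v)$ has smooth boundary $\gamma(\theta)$ with radius of curvature $\varrho(\theta)$, then*
$$\Big|I_f(v)-I_f(\tilde v)-\int f(\gamma)\,w\varrho\,d\theta\Big|\le\tfrac12C_f\|w\|^2 .$$
3. *For $f=z^{-n}$ with $n=3,4$, we have $|I_f(v)|\le\ell_n\|v\|+3.65\|v\|^2$, where $\ell_3=0.8863$ and $\ell_4=0.6473$. For $n=3$ we also have $|I_f(v)-I_f(\tilde v)|\le1.1\|w\|$.*

*Proof.* By approximation, we may assume that the sets are smooth and strictly convex. At an admissible $v$, with $\varrho=1+v+v''$, the first two variations are
$$dI_f(w)=\int f w\varrho\,d\theta,\qquad d^2I_f(w,\tilde w)=\int\big(\partial_\nu f\,w\tilde w\varrho+f(w\tilde w-w'\tilde w')\big)d\theta ,$$
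where $\partial_\nu$ is the outward normal derivative. The second formula uses one integration by parts. Integrating the term $v''$ by parts and using (1), we get
$$\int|w|\varrho\le\Big(\sqrt{\tfrac{4\pi}3}+\tfrac{10}3\|v\|\Big)\|w\|\le2.16\|w\|,$$
$$\int w^2\varrho\le\Big(1.023\cdot\tfrac23+\tfrac{16}3\sqrt{\tfrac3{2\pi}}\,\|v\|\Big)\|w\|^2\le0.81\|w\|^2 .$$
Thus $|d^2I_f(w,\tilde w)|\le C_f\|w\|\|\tilde w\|$. Admissible functions form a convex set, so items 1 and 2 follow.

For $f=z^{-n}$ we have $I_f(0)=0$. The first variation at $0$ is $\pi$ times the $n$-th Fourier coefficient of $w$, so its norm is $\sqrt{2\pi/(n^2-1)}\le\ell_n$. Finally, $C_f\le6.25$ for $n=3$ and $C_f\le7.3$ for $n=4$. This gives item 3. ∎

## 3. Two inequalities.

**Proposition 1.** *The holes of $M$ are bounded and convex. There exist a positive semidefinite matrix $D$ with diagonal $(t_2,t_1)$, a function $\vartheta\in C^{1,1}(\mathbb R^2)$, and a union $\mathcal H$ of disjoint translates of the holes, one for each hole, with the following properties.*

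1. *$\mathcal H$ and $\nabla^2\vartheta$ are invariant under the lattice $(I+\frac12D)\mathbb Z^2$, and $\nabla^2\vartheta=I$ on $\mathcal H$.*
2. *$\Delta\vartheta=2(\mathbf 1_{\mathcal H}-\mu)$, where $\mu\ge0$ vanishes on $\mathcal H$.*
3. *If $|\mu|$ is the integral of $\mu$ over a period cell, then*
$$\det D=4\,(1-\mathfrak a^+-\mathfrak a^-+|\mu|). \tag{2}$$
4. *If $\mu=0$, then over each noncritical value we have either $n=0$, or $n=2$ and $\nabla u_1=\pm\nabla u_2$.*

*Proof.* Push forward by $\Pi$ the matrix valued measure $(\delta_{ab}-N_aN_b)\,dA$, $a,b\in\{1,2\}$. We obtain a periodic, positive semidefinite, absolutely continuous measure on $\mathbb R^2$, with density
$$T=\sum_iT_i,\qquad T_i=W_iI-\frac{\nabla u_i\otimes\nabla u_i}{W_i},\qquad\det T_i=1 .$$
The first variation formula for horizontal vector fields independent of $x_3$ says that $\operatorname{div}T=0$. Hence there is a convex function $\varphi$ with
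$$\varphi_{11}=T_{22},\qquad\varphi_{22}=T_{11},\qquad\varphi_{12}=-T_{12}.$$
Let $D$ be the mean of $\nabla^2\varphi$. At noncritical values, Minkowski's determinant inequality gives
$$\det\nabla^2\varphi\ge n^2, \tag{3}$$
with equality only if all the $T_i$ coincide.

The function $\varphi$ is affine on each hole. The set where it equals that affine function is convex. Its interior misses $\Pi(\widetilde M)$, because $\operatorname{tr}T$ dominates the projected area. So each hole is convex. An unbounded hole would have infinite area, hence would meet one of its $\mathbb Z^2$-translates and coincide with it. It would then contain a line, and the connected periodic surface $\widetilde M$ would lie in a halfspace. Thus the holes are bounded.

Given $z\in\mathbb R^2$, let $x(z)$ be the unique point with $z\in x+\frac12\partial\varphi(x)$. The map $x(z)$ is a Lipschitz gradient, and its differential $J$ satisfies $0\le J\le I$. Define $\vartheta$ by $\nabla\vartheta=2x(z)-z$, and let $\mathcal H$ be the preimage of the holes under $x$. Over each hole, $x(z)$ is a translation. Also
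$$x\big(z+(I+\tfrac12D)k\big)=x(z)+k\qquad\text{for }k\in\mathbb Z^2.$$
This proves item 1. Next,
$$\Delta\vartheta=2\operatorname{tr}J-2=2\det J-2\det(I-J).$$
Where $x(z)$ is noncritical, this equals $2(1-\frac14\det\nabla^2\varphi)\det J$. Outside $\mathcal H$ we have $n\ge2$, so it is nonpositive by (3). The critical values form a null set, so $\det J=0$ almost everywhere on their preimage. This proves item 2.

The mean of $J$ is $(I+\frac12D)^{-1}$. Therefore the integral of $\Delta\vartheta$ over a cell is $2-\frac12\det D$, which is (2). Item 4 is the case of equality in (3), since $T_i$ determines $\nabla u_i$ up to sign. ∎

**Proposition 2.** *The sum of the perimeters of the positive holes is at most $t_3$. The same holds for the negative holes.*

*Proof.* Over a noncritical value outside the holes, $\Omega^+$ meets the vertical circle in finitely many intervals $(u_b,u_t)$. Define
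$$V=\frac12\sum(u_t-u_b)(\xi_t-\xi_b),$$
where the sum runs over these intervals, and put $V=0$ on the holes. This is a bounded vector field on $\mathbb R^2/\mathbb Z^2$. The map $p\mapsto p/\sqrt{1+|p|^2}$ is odd and monotone, so $(\nabla u_t+\nabla u_b)\cdot(\xi_t+\xi_b)\ge0$. Hence, away from the critical values,
$$\operatorname{div}V=\frac12\sum(\nabla u_t-\nabla u_b)\cdot(\xi_t-\xi_b)\le\sum_i\frac{|\nabla u_i|^2}{W_i}.$$
The function $\operatorname{div}V$ is integrable, and the right-hand side has integral $t_3$.

Now let $x$ be a generic point of an arc of critical values. The circle over $x$ meets $M$ only at transverse points and at folds. Define $V_0(x)$ by the formula for $V$, using the transverse points alone, with $V_0(x)=0$ if there are none. Let $V_{\mathbf n}$ be the limit of $V$ at $x$ from the side into which the unit normal $\mathbf n$ points. We claim that
$$V_{\mathbf n}\cdot\mathbf n\le V_0\cdot\mathbf n. \tag{4}$$

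Indeed, each fold that opens to this side creates a thin interval. If the thin interval lies in $\Omega^+$, it contributes nothing in the limit. If it lies in $\Omega^-$, it cuts an interval of $\Omega^+$. The piece below the cut acquires a new top with $\xi_t\cdot\mathbf n=-1$, and the piece above acquires a new bottom with $\xi_b\cdot\mathbf n=1$. Since $|\xi_i|\le1$, neither change can increase $(\xi_t-\xi_b)\cdot\mathbf n$. If there are no transverse points, the circle lies in the closure of one side, and $V_{\mathbf n}\cdot\mathbf n$ is $0$ or $-1$. This proves (4).

Adding (4) for the two sides gives $V_{\mathbf n}\cdot\mathbf n-V_{-\mathbf n}\cdot\mathbf n\le0$. On the boundary of a positive hole this quantity equals $-1$. Indeed, $V=0$ inside the hole, while outside it the whole circle is cut by folds into intervals of total length $1$. Apply the divergence theorem on each component of the noncritical set and add. We find that $\int\operatorname{div}V$ is at least the total perimeter of the positive holes. The proof for the negative holes is the same. ∎

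## 4. The P surface.

We use the following classical facts [21, 9, 20]. The surface $P$ has cubic symmetry and is invariant under the translation by $(\frac12,\frac12,\frac12)$. It is symmetric in the planes $x_3=0$ and $x_3=\frac12$, and meets each of them in one convex curve. Between these planes it is a graph over the torus minus the two disks bounded by these curves. Its Gauss map $g$ and height differential are related by
$$dh=\text{const}\cdot \frac{g\,dg}{\sqrt{g^8+14g^4+1}}.$$

Put $\tau=\frac23\operatorname{Area}(P)$ and $\lambda=\tau/2\pi$. For $P$ we have $t_1=t_2=t_3=\tau$ and $D=\tau I$. There is one hole of each sign. Its perimeter is the flux $\tau$, because the conormal is vertical along a horizontal curve of symmetry.

The two sheets of $P$ have the same $T_i$, so $\det\nabla^2\varphi=4$ outside the holes. The gradient of $\varphi$ extends continuously to the boundaries of the holes from both sides. It has no jump there, since $T$ is absolutely continuous. Hence $\mu=0$.

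Each hole is a translate of $\lambda K_0$, where $K_0=K(v_0)$ has perimeter $2\pi$. By the Weierstrass representation, the radius of curvature of $K_0$ is
$$\varrho_0(\theta)=\frac m{|1+\kappa e^{4i\theta}|}=\sum_{n\in\mathbb Z}a_ne^{4in\theta},\qquad\kappa=7-4\sqrt3,$$
with $m$ chosen so that $a_0=1$. The binomial series gives $a_{-n}=a_n$, $|a_{n+1}|\le\kappa|a_n|$, and
$$m=0.998709\ldots,\qquad a_1=-0.035921\ldots,\qquad a_2=0.001934\ldots$$
Therefore
$$\delta_0:=\|v_0\|^2=2\pi\sum_{n\ge1}\frac{a_n^2}{16n^2-1}=0.0005408\ldots,\qquad\|v_0\|<0.02326 .$$
Equation (2) now reads
$$\tau^2+\frac{2\tau^2}\pi-4=8\lambda^2\delta_0 , \tag{5}$$
so $\tau=1.56340\ldots$ and $\lambda=0.24882\ldots$ By item 1 of Lemma 1, any function $Q$ holomorphic on $|z|\le1.023$ satisfies
$$\Big|\int_{K_0}Q\,dA-\pi Q(0)\Big|\le0.0503\sup|Q|. \tag{6}$$

### 4.1. The lattice.

From now on we identify the plane of $\vartheta$ with $\mathbb C$ and rescale it, replacing $\vartheta(z)$ by $\lambda^{-2}\vartheta(\lambda z)$. For $P$ the period lattice becomes $L_0=\Lambda\mathbb Z[i]$, and after a translation $\mathcal H$ is the interior of $K_0+L_*$. Here
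$$\Lambda=\frac{1+\tau/2}\lambda=7.1605\ldots,\qquad Y_0=\frac{1+i}2\Lambda,\qquad L_*=Y_0\mathbb Z[i]=L_0\cup(L_0+Y_0).$$

Let $Z_n$ be the sum of $|\omega|^{-n}$ over the nonzero Gaussian integers. It decreases with $n$, and $Z_3<9.04$, $Z_4<6.03$, $Z_8<4.3$. We shall often use that, for $0\le t<5$ and $n-j\ge3$,
$$\sum_{\omega\in L_*-\{0\}}\frac{|\omega|^j}{(0.995|\omega|-t)^n}\le\frac{5.064^j\,Z_{n-j}}{(5.037-t)^n}. \tag{7}$$
The same bound holds for $L_0$, with $7.161$ and $7.124$ in place of $5.064$ and $5.037$.

Let $\wp$ be the Weierstrass function of $L_0$, and let
$$G=\sum_{\omega\in L_0-\{0\}}\omega^{-4}=3.1512\ldots\cdot\Lambda^{-4}=0.0011986\ldots$$
Since $L_0$ is a square lattice,
$$\Big(\sum_{L_0}(z+\omega)^{-3}\Big)^2=\wp(\wp^2-15G),\qquad\sum_{L_0}(z+\omega)^{-4}=\wp^2-5G,\qquad\wp(z+Y_0)=-\frac{15G}{\wp(z)}. \tag{8}$$
The Laurent series of $\wp$ gives
$$|\wp(z)-z^{-2}|\le0.0024\ \text{ for }|z|\le0.8,\qquad|\wp(z)-z^{-2}|\le0.0236\ \text{ for }|z|\le2.5. \tag{9}$$

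### 4.2. A Lagrange multiplier.

The next function will be used to cancel the first variation of the deficit at $K_0$.

**Lemma 2.** *There are a constant $c$ and a function $f_0(z)=\sum_{n\ge1}b_nz^{-4n}$, holomorphic for $|z|>0.975$, such that $F(z)=c+\sum_{\omega\in L_*}f_0(z+\omega)$ satisfies*
$$\operatorname{Re}F=\frac1{\varrho_0}-1\quad\text{on }\partial K_0 .$$
*Moreover $|F|\le0.092$ and $|F'|\le0.42$ for $0.976\le|z|\le1.023$, and*
$$|c|\le0.013,\qquad|b_1|\le0.083,\qquad|b_n|\le0.012\quad(n\ge2).$$

*Proof.* The curve $\partial K_0$ is the image of $\zeta=e^{i\theta}$ under
$$z(\zeta)=\sum_{n\in\mathbb Z}\frac{a_n}{4n+1}\zeta^{4n+1}.$$
On $0.95\le|\zeta|\le1.05$ we have $|z/\zeta-1|\le0.0212$ and $|z'-1|\le0.079$. By the argument principle there is an inverse $\zeta(z)$ on the annulus $\mathcal A'=\{0.975\le|z|\le1.025\}$. It satisfies
$$|\zeta|^{-4}\le1.204,\qquad|(\zeta^{-4})'|\le5.48,\qquad|\zeta^{-4}-z^{-4}|\le0.097 .$$

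Let $\vartheta$ be the potential of $P$. The function $2\vartheta_z$ is holomorphic outside $K_0+L_*$, and equals $\bar z+\text{const}$ on $\partial K_0$. Its derivative there is $d\bar z/dz=-e^{-2i\theta}$. Thus $\Xi=(2\vartheta_{zz})^2$ is an $L_*$-periodic holomorphic function which continues $\zeta(z)^{-4}$. By the maximum principle, $|\Xi|\le1$ outside $K_0+L_*$.

Write $1/\varrho_0-1=\operatorname{Re}H(e^{-4i\theta})$, with $H(\xi)=\sum_{n\ge0}h_n\xi^n$. The binomial series gives
$$|h_0|\le0.0026,\qquad|h_1|\le0.07185,\qquad|h_n|\le0.26\,\kappa^n\quad(n\ge2).$$
Put $F=H(\Xi)$. On $\mathcal A'$ we obtain
$$|F|\le0.092,\qquad|F'|\le0.42,\qquad|F-h_1z^{-4}|\le0.012 .$$
Since $F(iz)=F(z)$, its Laurent series on $\mathcal A'$ is a series in $z^4$. Let $f_0$ be its principal part. Cauchy's estimates on $|z|=0.975$ give the bounds for $b_n$. The difference $F-\sum f_0(\cdot+\omega)$ is entire and periodic, hence a constant $c$. Taking the mean over a circle gives $|c|\le0.012+|\sum_{\omega\ne0}f_0(\omega)|\le0.013$. ∎

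The bounds for $b_n$ imply
$$|f_0'(z)|\le0.34\,|z|^{-5},\qquad|f_0''(z)|\le1.7\,|z|^{-6}\qquad\text{for }|z|\ge3.2. \tag{10}$$

## 5. Surfaces of small area.

In Sections 5 to 7 we assume that $\operatorname{Area}(M)\le\operatorname{Area}(P)$. After permuting the coordinates, $t_3\le t_2\le t_1$. Write
$$p=t_3=\tau-s,\qquad\frac{t_1+t_2}2=\tau+\frac s2-y,\qquad\det D=\Big(\frac{t_1+t_2}2\Big)^2-e^2 .$$
Here $s\ge0$, $y=\operatorname{Area}(P)-\operatorname{Area}(M)\ge0$, and $\pm e$ are the eigenvalues of the traceless part of $D$.

By Proposition 2 and the isoperimetric inequality, $\mathfrak a^\pm\le p^2/4\pi$. Combining (2) and (5), we get
$$\tau y+e^2+4|\mu|+4\sum_\pm\Big(\frac{p^2}{4\pi}-\mathfrak a^\pm\Big)\le8\lambda^2\delta_0-\Big(\frac4\pi-1\Big)\tau s+\Big(\frac14+\frac2\pi\Big)s^2. \tag{11}$$
Every term on the left is nonnegative.

**Lemma 3.** $s<0.00063$.

*Proof.* The right-hand side of (11) is negative at $s=0.00063$ and at $s=0.4805$, hence between these values. So it suffices to exclude $p\le1.083$. We use Propositions 1 and 2 in the directions $x_1$ and $x_2$. The inequalities below remain true if $t_1$ is increased, so we may assume that $\sigma:=t_1+t_2$ equals $3\tau-p$. Put $\Delta=t_1-t_2\in[0,\sigma]$.

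The direction $x_2$ gives $t_1p+2t_2^2/\pi\ge4$, that is,
$$\frac{p(\sigma+\Delta)}2+\frac{(\sigma-\Delta)^2}{2\pi}\ge4 .$$
The left-hand side is convex in $\Delta$. At $\Delta=0.2$ and at $\Delta=\sigma$ it increases with $p\le1.083$, and is at most $3.91$. Hence $\Delta<0.2$.

For $i=1,2$, let $r_i^\pm$ be the largest inradius of a hole of sign $\pm$ in the direction $x_i$, or $0$ if there is no such hole. Bonnesen's inequality [14] says that a convex set of perimeter $q$ and inradius $r$ has area at most $rq-\pi r^2$. So these holes have total area at most $r_i^\pm t_i-\pi(r_i^\pm)^2$.

A circle in the direction $x_1$ and a circle in the direction $x_2$ meet when they have the same height. Therefore holes of opposite signs in these two directions occupy disjoint ranges of $x_3$ modulo $1$. Each hole is also disjoint from its own translates. It follows that
$$r_1^++r_2^-\le\tfrac12,\qquad r_1^-+r_2^+\le\tfrac12 .$$
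If $r+r'\le\frac12$, then, since $\sigma>\pi$,
$$rt_1+r't_2-\pi(r^2+r'^2)\le\frac\sigma4-\frac\pi8+\frac{\Delta^2}{8\pi}.$$
Adding (2) for the two directions, we find
$$8\le p\sigma+2\sigma-\pi+\frac{\Delta^2}\pi .$$
The product $(p+2)\sigma$ increases with $p\le1.083$, so it is less than $11.122$. The right-hand side is therefore less than $7.994$, a contradiction. ∎

**Proposition 3.** *There exist admissible functions $v^\pm$, points $c^\pm\in\mathbb C$, a real linear map $Az=(1+\alpha)z+\beta\bar z$ with $\alpha\in\mathbb R$, and a bounded function $\nu$ invariant under $L=AL_0$, such that the rescaled potential of $M$ has the following properties.*

1. *$\Delta\vartheta=2(\chi-\nu)$, where $\chi$ is the sum of the indicator functions of the sets $c^\pm+\omega+K(v^\pm)$, $\omega\in L$.*
2. *The disks $c^\pm+\omega+B$ are disjoint. On each of them $\chi=1$, $\nu=0$ and $\nabla^2\vartheta=I$.*
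3. *If $|\nu|$ denotes the $L^1$ norm of $\nu$ on a cell, then*
$$\|v^+\|^2+\|v^-\|^2+0.19\,|\nu|+|\alpha|+50\,|\beta|^2\le2\delta_0. \tag{12}$$
4. *If $\|v^+\|^2+\|v^-\|^2=2\delta_0$, then $\mu=0$ and $\lambda K(v^+)$ is a translate of the closure of a hole.*

*Proof.* We first work in the original scale. By (11) and Lemma 3, there are holes of both signs. For each sign, let $C^\pm$ be a hole of largest perimeter $q^\pm$. The other holes of that sign have total perimeter at most $p-q^\pm$, so their total area is at most $q^\pm(p-q^\pm)/4\pi$. Hence
$$\frac{p^2}{4\pi}-\mathfrak a^\pm\ge\delta(C^\pm)+\frac{p(p-q^\pm)}{4\pi}.$$
Dividing (11) by $4$ and using Lemma 3, we get
$$\sum_\pm\delta(C^\pm)+0.1066\,s+0.39\,y+\frac{e^2}4+|\mu|+0.124\sum_\pm(p-q^\pm)\le2\lambda^2\delta_0. \tag{13}$$

Inside $\mathcal H$, replace each translate of $C^\pm$ by its outer parallel body of perimeter $\tau$. After rescaling, these bodies are the sets $c^\pm+\omega+K(v^\pm)$, with $\|v^\pm\|^2=\lambda^{-2}\delta(C^\pm)$. Define $\nu$ by item 1. It accounts for $\mu$, for the added collars and for the remaining holes. Thus
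$$\lambda^2|\nu|\le|\mu|+\sum_\pm\frac{\tau^2-(q^\pm)^2+(p-q^\pm)^2}{4\pi}\le|\mu|+2\lambda s+\lambda\sum_\pm(p-q^\pm).$$
The period lattice is $AL_0$, with
$$\alpha=\frac{s/2-y}{2+\tau},\qquad|\beta|=\frac{|e|}{2+\tau}.$$
Substituting these expressions in (13) gives (12). In particular $v^\pm$ are admissible.

By (13), the rescaled collars have width $(\tau-q^\pm)/\tau<0.00041$. So each original hole contains the disk of radius $0.9765$ about its center, and no collar reaches the concentric disk of radius $0.976$. This proves item 2. Under the hypothesis of item 4, (13) forces $\mu=0$, $s=0$ and $q^\pm=\tau$. ∎

We write $K^\pm=K(v^\pm)$ and
$$Y=c^--c^+,\qquad\eta=|\alpha|+|\beta|,\qquad w^\pm=v^\pm-v_0,\qquad\varepsilon^2=\|w^+\|^2+\|w^-\|^2 .$$
Inequality (12) implies
$$\eta\le0.005,\qquad|\nu|\le0.006,\qquad\varepsilon\le0.066. \tag{14}$$
Our goal is to prove that $\varepsilon=0$.

## 6. The position of the holes.

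### 6.1. Moment identities.

**Lemma 4.** *Let $f$ be holomorphic for $|z|>0.975$, with $f=O(|z|^{-3})$ at infinity. Then*
$$I_f(v^\pm)+\sum_{\omega\in L-\{0\}}\int_{K^\pm}f(z+\omega)\,dA+\sum_{\omega\in L\pm Y}\int_{K^\mp}f(z+\omega)\,dA=\int_{\mathbb C}f(z-c^\pm)\,\nu\,dA. \tag{15}$$

*Proof.* Translate so that $c^\pm=0$. The assertion is that $\int_{\mathbb C-B}f\Delta\vartheta\,dA=0$. Since $f\Delta\vartheta=4\partial_{\bar z}(f\vartheta_z)$, this integral reduces to boundary integrals of $f\vartheta_z\,dz$. The one at infinity vanishes because $\vartheta_z=O(|z|)$. On $\partial B$ we have
$$2\vartheta_z=\bar z+\text{const}=0.976^2/z+\text{const},$$
so that integral vanishes too, by Cauchy's theorem. ∎

### 6.2. A first estimate.

**Lemma 5.** *There is $d\in\mathbb C$ with $|d|\le0.8$ such that $L+Y=A(L_0+Y_0)+d$.*

*Proof.* For $n=3,4$, put
$$E_n(z)=\sum_{\omega\in L}(z+\omega)^{-n},\qquad G_n(L)=\sum_{\omega\in L-\{0\}}\omega^{-n},\qquad U_n(t)=t^{-n}+\frac{Z_n}{(7.124-t)^n}.$$
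The function $\sum_L|z+\omega|^{-n}$ is periodic and subharmonic off $L$. By the maximum principle and (7), it is at most $U_n(t)$ whenever $\operatorname{dist}(z,L)\ge t$ and $t\le2.78$. The same holds for $L_0$. Note that $U_n(0.976)\le1.12$.

Let $r=\operatorname{dist}(Y,L)\ge1.952$ and $r'=\min(r,2.8)-1.023$. Apply (15) to $f=z^{-n}$, and replace $K^\pm$ by the unit disk using Lemma 1. By the mean value property, the main term is $\pi(G_n(L)+E_n(\pm Y))$, and its modulus is the same for both signs. Put $x^2=\frac12(\|v^+\|^2+\|v^-\|^2)$. Averaging the two resulting inequalities, we get
$$\pi\,|G_n(L)+E_n(Y)|\le\Big(\ell_n+2.16\Big(\frac{Z_n}{6.101^n}+U_n(r')\Big)\Big)x+3.65x^2+1.12\,|\nu| .$$
By (12), $1.12|\nu|\le11.8(\delta_0-x^2)$. After this substitution the right-hand side increases with $x\in[0,\sqrt{\delta_0}]$. Since $G_3(L)=0$, we obtain
$$|E_3(Y)|\le0.0072+0.016\,\big(0.0399+U_3(r')\big), \tag{16}$$
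$$|G_4(L)+E_4(Y)|\le0.00543+0.016\,\big(0.0044+U_4(r')\big). \tag{17}$$

Suppose that $r\le2.8$, and choose $Y$ modulo $L$ so that $|Y|=r$. Then $(r/r')^4\le19.5$, so the right-hand side of (17) is at most $0.00562+0.312\,r^{-4}$. To bound the left-hand side from below, compare $L$ with $L_0$. By (7) and (14), this changes $G_4$ by at most $0.00005$, and $E_4(Y)-Y^{-4}$ by at most $0.00058$. For $L_0$, the Taylor series gives
$$\Big|\sum_{\omega\ne0}(Y+\omega)^{-4}-G\Big|\le\frac{4.3}{\Lambda^4}\sum_{j\ge1}\binom{4j+3}3\Big(\frac{2.8}\Lambda\Big)^{4j}\le0.0015 .$$
So the left-hand side of (17) is at least $r^{-4}-0.00453$. Hence $0.688\,r^{-4}\le0.01015$, which gives $r>2.86$, a contradiction.

Thus $r>2.8$ and $r'=1.777$. The right-hand sides of (16) and (17) are then less than $0.01164$ and $0.00723$. Put $Y'=A^{-1}Y$, so that $\operatorname{dist}(Y',L_0)\ge2.78$. Replacing $(L,Y)$ by $(L_0,Y')$ changes $E_n$ by at most $(0.995^{-n}-1)\,U_n(2.78)$. This is less than $0.0024$ for $n=3$ and $0.0007$ for $n=4$. By (8), the value $\wp=\wp(Y')$ satisfies
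$$|\wp|\,|\wp^2-15G|\le0.0141^2,\qquad|\wp^2-4G|\le0.008 .$$
The second inequality gives $|\wp^2-15G|\ge0.00518$. Using the first one three times, we get successively
$$|\wp|\le0.0384,\qquad|\wp|\le0.0121,\qquad|\wp|\le0.01115 .$$
By (8), $|\wp(Y'-Y_0)|>1.61$. By (9) and the maximum principle, $|\wp|<1.61$ at distance at least $0.79$ from $L_0$. So $Y'-Y_0$ lies within $0.79$ of $L_0$, and the lemma follows from (14). ∎

### 6.3. A linear estimate.

**Lemma 6.** $|d|\le29\,(\varepsilon+|\nu|)$.

*Proof.* Let $\Psi(z)=\sum_{\omega\in L_0+Y_0}(z+A\omega)^{-3}$, an odd function. Apply (15) to $f=z^{-3}$, and now replace $K^\pm$ by $K_0$. The first two terms then vanish, since $K_0=-K_0$, and the third becomes $\pm\int_{K_0}\Psi(z+d)\,dA$. By (7) with $t=1.823$, the suprema on $\mathcal A$ of the two lattice sums add up to at most $0.273$. Averaging over the two signs and using Lemma 1, we get
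$$\Big|\int_{K_0}\Psi(z+d)\,dA\Big|\le(1.1+2.16\cdot0.273)\frac{\|w^+\|+\|w^-\|}2+1.12|\nu|\le1.2\,\varepsilon+1.12\,|\nu| .$$

For $|\zeta|\le0.8$, equations (7), (8) and (9) give
$$|\Psi'(\zeta)-15G|\le3\,(0.00014+0.00045).$$
Here the first term bounds $|\wp(Y_0+\zeta)|^2$, and the second bounds the effect of $A$. Also $|\Psi'|\le0.17$ on $|z|\le1.823$, by (7). Hence (6) gives
$$\operatorname{Re}\int_{K_0}\Psi'(z+\zeta)\,dA\ge\pi(15G-0.00177)-0.0503\cdot0.17\ge0.042 .$$
Since $\int_{K_0}\Psi\,dA=0$, integration from $\zeta=0$ to $\zeta=d$ yields $0.042\,|d|\le1.2\,\varepsilon+1.12\,|\nu|$. ∎

## 7. Uniqueness around the P surface.

**Proposition 4.** $v^+=v^-=v_0$.

*Proof.* Let $f_0$, $c$ and $F$ be given by Lemma 2. Put $R(z)=\sum_{\omega\in L_*-\{0\}}f_0(z+\omega)$, so that $F=c+f_0+R$.

*Step 1: the deficit.* Let $v=v_0+w$ be admissible. Since $\varrho_0=1+v_0+v_0''$, we have
$$\|v\|^2-\delta_0=\int(1-\varrho_0)\,w\,d\theta+\|w\|^2 .$$
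By Lemma 2, the integral is the first variation of $I_{\operatorname{Re}F}$ at $v_0$, and $C_{\operatorname{Re}F}\le0.65$. Also $|K(v)|-|K_0|=\delta_0-\|v\|^2$. Item 2 of Lemma 1 therefore gives
$$(1+\operatorname{Re}c)\sum_\pm\big(\|v^\pm\|^2-\delta_0\big)\ge0.67\,\varepsilon^2-|\mathcal E|, \tag{18}$$
where
$$\mathcal E=\sum_\pm\big(I_{f_0+R}(v^\pm)-I_{f_0+R}(v_0)\big).$$

*Step 2: the moment identity.* Lemma 4, applied to $P$ itself, says that $I_{f_0+R}(v_0)=0$. Let $d_\omega=d$ for $\omega\in L_0+Y_0$ and $d_\omega=0$ for $\omega\in L_0$. Adding the two identities (15) for $M$, with $f=f_0$, we find
$$\mathcal E=\int_{\mathbb C/L}\Phi\,\nu\,dA-\sum_\pm\int_{K^\pm}Q_\pm\,dA ,$$
where
$$\Phi(z)=\sum_\pm\sum_{\omega\in L}f_0(z-c^\pm+\omega),\qquad Q_\pm(z)=\sum_{\omega\in L_*-\{0\}}\big(f_0(z+A\omega\mp d_\omega)-f_0(z+\omega)\big).$$
We split $Q_\pm=Q_\pm^{(1)}+Q^{(2)}_\pm$. The first part is the effect of the displacement,
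$$Q^{(1)}_\pm(z)=R_1(z\mp d)-R_1(z),\qquad R_1(z)=\sum_{\omega\in L_0+Y_0}f_0(z+\omega).$$
The second is the effect of the change of lattice,
$$Q^{(2)}_\pm(z)=\sum_{\omega\in L_*-\{0\}}\big(f_0(z+A\omega\mp d_\omega)-f_0(z+\omega\mp d_\omega)\big).$$

*Step 3: the displacement.* By (8), the term $b_1z^{-4}$ contributes $b_1\wp(Y_0+z)^2$ to $R_1(z)-R_1(0)$. For $|z|\le2.5$ this is at most $0.001445$ in modulus, by (9). The remaining terms contribute at most $0.00004$, by (7). Since $R_1(iz)=R_1(z)$, Schwarz's lemma and Cauchy's estimates give
$$|R_1(z)-R_1(0)|\le0.0015\,|z/2.5|^4\quad(|z|\le2.5),\qquad|R_1'(z)|\le0.00181\quad(|z|\le1.823).$$
In particular,
$$\sup_{\mathcal A}|Q^{(1)}_\pm|\le0.00181\,|d|. \tag{19}$$

The holomorphic function $\Theta(\zeta)=\int_{K_0}(R_1(z+\zeta)-R_1(z))\,dA$ satisfies $\Theta(0)=0$ and $\Theta(i\zeta)=\Theta(\zeta)$. For $|\zeta|=1.47$, inequality (6) gives
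$$|\Theta(\zeta)|\le0.0015\,\big(\pi(1.47/2.5)^4+0.1006\big).$$
By Schwarz's lemma again,
$$\Big|\int_{K_0}Q^{(1)}_\pm\,dA\Big|\le0.000155\,|d|^4. \tag{20}$$

*Step 4: the lattice.* By (7) and (10),
$$\sup_{\mathcal A}|Q^{(2)}_\pm|\le0.031\,\eta. \tag{21}$$
Let $\tilde f(\zeta)=\int_{K_0}f_0(z+\zeta)\,dA$. For $|\zeta|\ge4.237$, (6) and (10) give
$$|\tilde f'(\zeta)|\le1.16\,|\zeta|^{-5},\qquad|\tilde f''(\zeta)|\le5.8\,|\zeta|^{-6}.$$
Expanding $\tilde f$ at the points $\omega$ and using (7) with $t=0.8$, we get
$$\Big|\int_{K_0}Q^{(2)}_\pm\,dA-\sum_{\omega\in L_*-\{0\}}(\alpha\omega+\beta\bar\omega)\tilde f'(\omega)\Big|\le0.031\,\eta|d|+0.08\,\eta^2 .$$
Since $\tilde f(i\zeta)=\tilde f(\zeta)$, the term $\bar\omega\tilde f'(\omega)$ changes sign when $\omega$ is multiplied by $i$. So the coefficient of $\beta$ vanishes, and
$$\Big|\int_{K_0}Q^{(2)}_\pm\,dA\Big|\le0.03\,|\alpha|+0.031\,\eta|d|+0.08\,\eta^2. \tag{22}$$

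*Step 5: conclusion.* For $z\in\partial B$ we have $\Phi(c^\pm+z)=F(z)-c+Q_\pm(z)$. This has modulus at most $0.107$, by Lemma 2, (19) and (21). By the maximum principle, the same bound holds outside the disks $c^\pm+\omega+B$, hence wherever $\nu\ne0$.

We pass from $K^\pm$ to $K_0$ by item 1 of Lemma 1. Then (19) to (22) give
$$|\mathcal E|\le0.107|\nu|+2.16\sqrt2\,(0.00181|d|+0.031\eta)\,\varepsilon+0.00031|d|^4+0.06|\alpha|+0.062\,\eta|d|+0.16\,\eta^2 .$$
By Lemmas 5 and 6, it follows that
$$|\mathcal E|\le0.107|\nu|+0.161\,\varepsilon(\varepsilon+|\nu|)+0.167(\varepsilon+|\nu|)^2+1.9\,\eta\varepsilon+1.8\,\eta|\nu|+0.06|\alpha|+0.16\,\eta^2 .$$
Now use (14), together with
$$1.9\,\eta\varepsilon\le0.05\,\varepsilon^2+18.1\,\eta^2,\qquad\eta^2\le|\beta|^2+0.01|\alpha|.$$
The result is
$$|\mathcal E|\le0.38\,\varepsilon^2+0.15\,|\nu|+0.25\,|\alpha|+19\,|\beta|^2 .$$
On the other hand, by (12) the left-hand side of (18) is at most
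$$-0.987\,(0.19|\nu|+|\alpha|+50|\beta|^2).$$
Therefore
$$0.29\,\varepsilon^2+0.03\,|\nu|+0.7\,|\alpha|+30\,|\beta|^2\le0,$$
and so $\varepsilon=0$. ∎

## 8. The proof of Theorem 1.

Suppose that $\operatorname{Area}(M)\le\operatorname{Area}(P)$. It suffices to show that $M$ is a translate of $P$. The permutation of coordinates made in Section 5 is harmless, by the cubic symmetry of $P$.

By Proposition 4 and item 4 of Proposition 3, we have $\mu=0$, and $M$ has a hole $C$ which is a translate of a hole of $P$. Consider a generic point of $\partial C$. By item 4 of Proposition 1, exactly two graphs $u_1,u_2$ lie over the nearby points outside $C$, and $\nabla u_1=\pm\nabla u_2$. These graphs meet along a fold, where $\xi_1$ and $\xi_2$ tend to opposite unit vectors. So the sign is negative near the fold, and $u_1+u_2$ is constant there.

Thus the fold is a horizontal arc which projects onto an arc of $\partial C$, and the tangent planes of $M$ along it are vertical. A translate of $P$ contains the same arc, with the same tangent planes. By the uniqueness of the solution of Björling's problem and by analytic continuation, the two surfaces coincide. ∎
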